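\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\const}{\mathrm{const}}

\begin{document}

\title[Counting special Lagrangian spheres]
{Counting special Lagrangian spheres in Schoen's Calabi--Yau threefold}
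\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirror symmetry predicts that Joyce's count of special Lagrangian rational
homology spheres in a Calabi--Yau threefold equals a count of rational curves on
the mirror. We prove this for Ricci-flat metrics on Schoen's threefold near a
degeneration, in the classes mirror to curves of degree one over the base of the
abelian fibration. We construct the spheres and show that there are no others.
Their number is the genus zero Gromov--Witten invariant of the mirror.

As a consequence, these special Lagrangian counts have the generating function
$\Phi(x_1)\Phi(x_2)$, where
$\Phi(x)=E_4(x)\prod_{j\ge1}(1-x^j)^{-12}=1+252x+5130x^2+\cdots$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A compact special Lagrangian submanifold of a Calabi--Yau threefold $X$ is rigid
if it is a rational homology sphere \cite{McLean}. Joyce \cite{Joyce02} proposed
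to count these spheres. For $\delta\in H_3(X,\ZZ)$ he considered the number
\[
 I(\delta)=\sum_{L}\frac{|H_1(L,\ZZ)|}{|G(L)|},
\]
where $L$ runs over the immersed special Lagrangian rational homology spheres in
the class $\delta$ and $G(L)$ is the automorphism group of the immersion. Mirror
symmetry should turn such a count into a count of stable sheaves, see
\cite[Conjecture 6.31]{Joyce08}. If $\delta$ is mirror to a primitive curve
class, the expected value of $I(\delta)$ is the genus zero Gromov--Witten
invariant of that class.

Mak and Ruddat \cite{MakRuddat} found evidence for this in the mirror quintic.
They lifted admissible tropical lines to Lagrangian rational homology spheres and
identified $|H_1(L,\ZZ)|$ with the tropical multiplicity. Two more steps are
needed to obtain a value of $I(\delta)$. The Lagrangians have to be made special,
and one has to show that the class contains no other special Lagrangian homology
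sphere. For Ricci-flat metrics, special Lagrangian spheres have been constructed
near nodal degenerations by Hein and Sun \cite{HeinSun}, and in collapsing K3
fibrations by Chiu and Lin \cite{ChiuLin}. Chiu, Li and Lin \cite{ChiuLiLin} lift
tropical curves to special Lagrangians in $T^*T^n$. These are existence theorems,
and they do not address the second step. In this paper we carry out both steps,
for Ricci-flat metrics on Schoen's threefold.

By a \emph{block} we mean a quadruple $(S,E,c,\kappa)$. Here $S$ is the blow-up
of $\PP^2$ in the nine distinct base points of a pencil of cubics, $E$ is a
smooth fibre of the resulting elliptic fibration, $c\in H_1(E,\ZZ)$ is a
primitive class and $\kappa$ is a K\"ahler class on $S$. Given two blocks, choose
coordinates $w_i$ on the bases of the fibrations with $E_i=\{w_i=0\}$, and put
\[
 X_T=\{w_1w_2=e^{-2T}\}\subset S_1\times S_2,\qquad T\in\CC .
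\]
For large $\re T$ this fibre product is Schoen's threefold \cite{Schoen}. It is
simply connected, has Hodge numbers $h^{1,1}=h^{2,1}=19$, and is fibred over
$\PP^1$ by abelian surfaces. Let $\omega_T$ be the Ricci-flat K\"ahler form in
the class
\[
 \kappa_1+\kappa_2+(4\pi\re T+\const)\,[\text{fibre}].
\]
The constant does not depend on $T$ and is fixed in Section~\ref{ss:metric}. The
metric has holonomy $SU(3)$.

The mirror of Schoen's threefold is again a Schoen threefold
$\check X=\check S_1\times_{\PP^1}\check S_2$, see \cite{HSS}, \cite{Gross}. A
curve class on $\check X$ is a pair $(\beta_1,\beta_2)$ of curve classes on the
two factors which have the same degree over $\PP^1$. In
Section~\ref{ss:lattice} we write down the mirror dictionary for these classes.
It consists of a lattice $W\subset H_3(X_T,\ZZ)$ of rank $20$ and an exact
sequence
\begin{equation}\label{eq:dictionary}
 0\longrightarrow\ZZ\alpha\longrightarrow W\stackrel{\beta}{\longrightarrow}
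 H_2(\check X,\ZZ)\longrightarrow0 ,
\end{equation}
where $\alpha$ is the class of the Strominger--Yau--Zaslow torus. The
\emph{degree} of $\delta\in W$ is the degree of
$\beta(\delta)=(\beta_1,\beta_2)$. If it is one, we write $k_i=(\beta_i^2+1)/2$
for the arithmetic genus of $\beta_i$. The genus zero Gromov--Witten invariant is
then
\begin{equation}\label{eq:GW}
 \GW_{(\beta_1,\beta_2)}(\check X)=n_{k_1}n_{k_2},\qquad
 \sum_{k\in\ZZ}n_kx^k=\prod_{j\ge1}(1-x^j)^{-12}.
\end{equation}
Thus $n_k=0$ for $k<0$, and $n_0,n_1,n_2,n_3,\ldots=1,12,90,520,\ldots$. The
main result is the following.

\begin{theorem}\label{t:main}
For every $k_0\ge0$ there is a dense set of blocks with the following property.
Let $X_T$ be built from two blocks in this set, and let $\delta\in W$ be a class
of degree one with $k_1,k_2\le k_0$. Suppose that $\im T$ lies in a fixed bounded
interval and that $\re T$ is sufficiently large. Then $(X_T,\omega_T)$ contains
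exactly $n_{k_1}n_{k_2}$ immersed special Lagrangian rational homology spheres in
the class $\delta$. Each of them is diffeomorphic to $S^3$, has no
automorphisms, and is embedded if $k_1=k_2=0$. In particular
\[
 I(\delta)=\GW_{\beta(\delta)}(\check X).
\]
The same holds for every almost Calabi--Yau structure sufficiently close to that
of $X_T$.
\end{theorem}

\begin{remark}
The lower bound on $\re T$ depends on $\delta$, so any finite set of classes of
degree one can be treated with a single metric. The last sentence of the theorem
covers the generic structures for which Joyce formulated his proposal. We know of
no earlier proof of the equality of $I(\delta)$ with Gromov--Witten invariants
for a Ricci-flat threefold with holonomy $SU(3)$.
\end{remark}

\begin{remark}
Classes of degree zero are treated in Remark~\ref{r:degreeZero}. We do not treat
degrees greater than one, where the limits may have multiplicities. We also prove
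nothing about the mirror quintic, or about the invariance of $I(\delta)$ under
large deformations.
\end{remark}

\begin{proof}[Sketch of proof of Theorem \ref{t:main}]
The metric $\omega_T$ has a long and almost flat neck. Its two halves are almost
isometric to parts of $S_1^\circ\times E_2$ and $E_1\times S_2^\circ$, where
$S_i^\circ=S_i\setminus E_i$ carries a hyperk\"ahler metric
(Proposition~\ref{p:metric}). After a hyperk\"ahler rotation, $S_i^\circ$ becomes
the complement of an elliptic curve in another rational surface $\check S_i$. A
rational curve of degree one in $\check S_i$ becomes a special Lagrangian plane
in $S_i^\circ$, and its product with a circle is a solid torus. Two such solid
tori can be glued to a special Lagrangian sphere (Proposition~\ref{p:matched}).

This requires the rational curves to be irreducible and immersed. We choose the
blocks so that the elliptic curve in $\check S_i$ has a normal bundle of large
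finite order, which gives irreducibility. To prove that the curves are immersed,
we degenerate to an elliptic surface and pass to the universal cover of a
neighbourhood of a nodal fibre (Lemma~\ref{l:immersed}).

The main point is that there are no other spheres. We use the vanishing of
$b_1(L)$ in three ways. First, it makes certain flat coordinates single valued on
$L$. Stokes' theorem then shows that $L$ is a graph along the whole neck
(Proposition~\ref{p:neck}), and that near each end it converges to the product of
a holomorphic curve and a circle. Second, it forces this curve to be rational.
Third, it prevents $L$ from smoothing any multiple point of the curve
(Proposition~\ref{p:ends}). The maximum principle shows that each pair of
rational curves accounts for only one sphere.
\end{proof}

\subsubsection*{The generating function}
Fix a section $\sigma_i$ of $\check S_i$. For $a_1,a_2\ge0$, there are finitely
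many classes $(\beta_1,\beta_2)$ of degree one with $k_i\ge0$ and
$\beta_i\cdot\sigma_i=a_i-1$. Choose a lift $\delta\in W$ of each. Let
$I_{a_1,a_2}$ be the sum of the numbers $I(\delta)$, computed for any metric to
which Theorem~\ref{t:main} applies for all these classes.

\begin{corollary}
We have $\sum I_{a_1,a_2}x_1^{a_1}x_2^{a_2}=\Phi(x_1)\Phi(x_2)$, where
\[
 \Phi(x)=E_4(x)\prod_{j\ge1}(1-x^j)^{-12}=1+252x+5130x^2+\cdots .
\]
\end{corollary}

\begin{proof}
A class of degree one on $\check S_i$ is uniquely of the form $\sigma+kF$, where
$F$ is the fibre class and $\sigma^2=-1$. The classes $\sigma$ correspond to the
vectors $v$ of the $E_8$ lattice, with $\sigma\cdot\sigma_i+1=|v|^2/2$. The theta
series of $E_8$ is the Eisenstein series $E_4$.
\end{proof}

\subsubsection*{Related work}
The decomposition of Schoen's threefold into two halves goes back to Kovalev, see
\cite{Gross}. Gluing along a long neck is the method of \cite{Kovalev} for
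metrics, and of Talbot \cite{Talbot} and Bera \cite{Bera} for calibrated
submanifolds. Lagrangian spheres in fibre products of elliptic surfaces appear in
\cite{STY}. In the $G_2$ setting, calibrated spheres labelled by $E_8\oplus E_8$
and dual to sections of Schoen's threefold were predicted in \cite{Braun}. Leung
\cite[Proposition 5]{Leung} observed that calibrated cycles in a product class
are products. The degeneration in Lemma~\ref{l:immersed} is the one used by Bryan
and Leung \cite{BryanLeung}, and by Chen \cite{Chen} to prove that rational
curves in primitive classes on general K3 surfaces are nodal.

\subsubsection*{Structure of the paper}
Section~\ref{s:classes} defines the mirror dictionary. In Section~\ref{s:setup}
we describe the Ricci-flat metric and the hyperk\"ahler rotation.
Section~\ref{s:curves} specifies the dense set of blocks and counts rational
curves on the rotated surfaces. We analyse an arbitrary special Lagrangian
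homology sphere along the neck in Section~\ref{s:neck}, and near the two ends in
Section~\ref{s:ends}. Theorem~\ref{t:main} is proved in Section~\ref{s:conclude}.

\section{From curves on the mirror to three-cycles}\label{s:classes}

\subsection{The neck of Schoen's threefold}
Let $(S,E,c,\kappa)$ be a block with elliptic fibration $\pi:S\to\PP^1$. We scale
$w$ so that the fibres over $|w|\le1$ are smooth, and fix a smooth trivialization
of $\pi$ over this disc which is the identity on $E$. Write
\[
 E=\CC/\ell(\ZZ+\tau\ZZ),\qquad \ell>0,\qquad \ell^2\im\tau=\kappa\cdot E,
\]
in such a way that the segment $[0,\ell]$ represents $c$. Let $z=p+iq$ be the
coordinate on $E$, and put $-\log w=t+i\theta$. The end of $S^\circ=S\setminus E$
is then $[0,\infty)\times Y$ with $Y=S^1_\theta\times E$. The circles
$\{q=\const\}$ in $E$, oriented by $dp$, are called \emph{horizontal}. The
manifold $S^\circ$ is simply connected. By Lefschetz duality, $H_3(S^\circ)=0$
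and $H_2(Y)\to H_2(S^\circ)$ is injective.

For two blocks, all this notation carries an index $i=1,2$. Put $\lambda=\re T$.
On $X_T$ we use the coordinate
\[
 \zeta=t+i\theta:=(t_1+i\theta_1)-T=T-(t_2+i\theta_2),
\]
and regard $t$ as a map $X_T\to[-\infty,\infty]$. The trivializations identify
\[
 \{t\le\lambda\}\ \text{ with a subset of }\ Z_1:=S_1^\circ\times E_2,\qquad
 \{t\ge-\lambda\}\ \text{ with a subset of }\ Z_2:=E_1\times S_2^\circ .
\]
The overlap $[-\lambda,\lambda]\times S^1_\theta\times E_1\times E_2$ is the
\emph{neck}. We identify the groups $H_3(X_T,\ZZ)$ by parallel transport in the
half-plane $\re T>0$.

\subsection{Homology classes}\label{ss:lattice}
Add a copy of $Y$ to $S^\circ$ at infinity and collapse the horizontal circles in
this copy. We obtain a closed $4$-manifold $\check S$ which contains a $2$-torus
$D$, the image of $Y$. Put $F=[D]$. The map $H_2(S^\circ)\to H_2(\check S)$ has
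image $F^\perp$, and its kernel is generated by $[E]$ and
$[S^1_\theta\times c]$. We will see in Section~\ref{ss:rotation} that
$(H_2(\check S),F)$ is isomorphic to the lattice of a rational elliptic surface
with its fibre class. So we can identify
\[
 H_2(\check X,\ZZ)=\{(\beta_1,\beta_2)\in H_2(\check S_1)\oplus H_2(\check S_2)
 \mid \beta_1\cdot F_1=\beta_2\cdot F_2\}.
\]

Choose horizontal circles $C_i\subset E_i$ and place them over a point of the
middle circle $\{t=0\}$ of the base. Let $G_i$ be a $2$-chain in the part
$\{t_i\le\lambda\}$ of $S_i^\circ$ with $\partial G_i=d\cdot C_i$, for the same
integer $d$. Then $G_i$ closes up to a class $[G_i]\in H_2(\check S_i)$ with
$[G_i]\cdot F_i=d$, and
\begin{equation}\label{eq:cycle}
 G_1\times C_2+C_1\times G_2
\end{equation}
is a $3$-cycle in $X_T$. Let $W$ be the group of classes of such cycles, and put
$\alpha=[S^1_\theta\times C_1\times C_2]$. This class has infinite order, since
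the holomorphic volume form has a non-zero integral over it.

\begin{lemma}\label{l:dictionary}
Sending the class of \eqref{eq:cycle} to $([G_1],[G_2])$ gives a well-defined map
$\beta$, and the sequence \eqref{eq:dictionary} is exact.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:cycle} is null-homologous. Intersecting with $\{t=0\}$
gives $d=0$, so $G_1$ and $G_2$ are cycles. By Mayer--Vietoris there is a class
$\xi\in H_3(S^1_\theta\times E_1\times E_2)$ which maps to $G_1\times c_2$ in
$H_3(Z_1)=H_2(S_1^\circ)\otimes H_1(E_2)$ and to $-c_1\times G_2$ in $H_3(Z_2)$.
Hence
\[
 G_i=[S^1_\theta\times a_i]+m_i[E_i]\quad\text{in }H_2(S_i^\circ),
 \qquad a_i\in H_1(E_i),\ m_i\in\ZZ .
\]
The component of $\xi$ in $H_1(S^1_\theta)\otimes H_1(E_1)\otimes H_1(E_2)$ is,
up to sign, equal to both $a_1\otimes c_2$ and $c_1\otimes a_2$. So
$a_i\in\ZZ c_i$, and $[G_i]=0$ in $H_2(\check S_i)$. Thus $\beta$ is well
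defined, and it is clearly surjective.

The kernel of $\beta$ is generated by $\alpha$, $[E_1\times C_2]$ and
$[C_1\times E_2]$. The last two classes vanish because $C_i$ bounds in
$S_i^\circ$.
\end{proof}

\subsection{The Gromov--Witten invariants}
Let $e_9$ be an exceptional class on the blow-up of $\PP^2$ in nine points, and
let $F$ be the anticanonical class. Bryan and Leung \cite{BryanLeung} proved that
the genus zero Gromov--Witten invariant of $e_9+kF$ is $n_k$.

Formula \eqref{eq:GW} is the degree one part of the prepotential of Hosono, Saito
and Stienstra \cite{HSS}. It follows from \cite{BryanLeung} and the degeneration
formula \cite{Li}. Indeed, $\check X$ degenerates to the union of
$\check S_1\times D_2$ and $D_1\times\check S_2$, where $D_i\subset\check S_i$ is
a smooth fibre. A genus zero curve in either piece is constant in the elliptic
factor. So the two relative invariants are the classes
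$n_{k_1}[\mathrm{pt}\times D_2]$ and $n_{k_2}[D_1\times\mathrm{pt}]$ on
$D_1\times D_2$, and their intersection number is $n_{k_1}n_{k_2}$.

\section{Geometric setup}\label{s:setup}

\subsection{Special Lagrangians}\label{ss:SL}
An \emph{almost Calabi--Yau structure} consists of a complex structure, a
K\"ahler form $\omega$ and a holomorphic volume form $\Omega$. An immersion
$f:L\to X$ of an oriented $3$-manifold is special Lagrangian of phase $\phi$ if
$f^*\omega=0$, $f^*\im(e^{-i\phi}\Omega)=0$ and $f^*\re(e^{-i\phi}\Omega)>0$. We
identify immersions that differ by a reparametrization. Such an immersion is
calibrated by $\re(e^{-i\phi}\Omega)$ for a metric conformal to the K\"ahler
metric \cite{HarveyLawson}, \cite{Joyce02}. Volumes refer to this metric. If $L$
is closed, then $\int_Lf^*\Omega=e^{i\phi}\vol(L)$.

We use the following standard facts, see \cite{Simon}. Consider special
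Lagrangian integral currents without boundary and with locally bounded mass, for
a convergent sequence of structures. A subsequence converges, as currents and as
varifolds, to a special Lagrangian integral current. By Allard's theorem and
elliptic regularity, the convergence is in $C^2$ near every point where the limit
is smooth with multiplicity one. If the currents come from immersions, then these
are embeddings over a neighbourhood of such a point, because calibrated sheets
cannot cancel.

We also use that an immersed special Lagrangian rational homology sphere persists
under small deformations of the almost Calabi--Yau structure, and that the
deformed immersion is locally unique \cite{McLean}, \cite[\S2.2]{Joyce02}.

\subsection{The Ricci-flat metric}\label{ss:metric}
In this section all estimates include derivatives, and the constant $\nu>0$ may
decrease from line to line. For a block, let $\Omega$ be the $2$-form on $S$ with
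a simple pole along $E$, normalized by
$\Omega=(dt+i\,d\theta)\wedge dz+O(e^{-t})$.

\begin{theorem}[{\cite{TianYau}, \cite{Hein}, \cite[Theorem D and \S4]{HHN}}]
\label{t:ALH}
There is a K\"ahler form $\omega=\hat\omega+\pi^*b+i\partial\bar\partial u$ on
$S^\circ$ with $\omega^2=\frac12\Omega\wedge\bar\Omega$. Here $\hat\omega$ is a
smooth closed $(1,1)$-form on $S$ in the class $\kappa$ with
$\hat\omega|_E=dp\wedge dq$, the smooth $2$-form $b$ on $\PP^1\setminus\{0\}$
equals $dt\wedge d\theta$ for large $t$, and $u=O(e^{-\nu t})$.
\end{theorem}

Both gluing arguments in this paper have exponentially small errors, so the
following crude estimate is enough.

\begin{lemma}\label{l:inverse}
Let $g_\lambda$ be metrics on a closed manifold which have uniformly bounded
geometry and are $C\lambda$-bi-Lipschitz to a fixed metric. Then the coexact
primitive $\xi$ of an exact form $\eta$ satisfies
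$\|\xi\|_{C^{1,1/2}}\le C\lambda^C\|\eta\|_{C^{0,1/2}}$. The inverse of the
Laplacian on functions of mean zero, from $C^{0,1/2}$ to $C^{2,1/2}$, also has
norm at most $C\lambda^C$.
\end{lemma}

\begin{proof}
For the fixed metric, $\eta$ has a primitive whose $L^2$-norm is at most
$C\|\eta\|_{L^2}$. For $g_\lambda$, the same primitive satisfies this bound with
$C\lambda^C$ in place of $C$, and the coexact primitive has the least $L^2$-norm.
Now apply local Schauder estimates. For the Laplacian, use the first statement
twice.
\end{proof}

Write $\Omega_i=(dt_i+i\,d\theta_i)\wedge\eta_i$, with $\eta_i$ a relative
$1$-form. Then $\Omega_T=d\zeta\wedge\eta_1\wedge\eta_2$ is a holomorphic volume
form on $X_T$. Let $b_T$ be the form on the base which equals $b_1$ for $t\le0$
and $b_2$ for $t\ge0$. Let $\rho(t)$ be a cut-off function which equals $1$ for
$t\le0$ and $0$ for $t\ge1$. Put
\[
 \tilde\omega_T=\hat\omega_1+\hat\omega_2+b_T
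 +i\partial\bar\partial\big(\rho(t)u_1+\rho(-t)u_2\big).
\]
We define $\omega_T$ to be the Ricci-flat form in the class of $\tilde\omega_T$.

\begin{proposition}\label{p:metric}
For large $\lambda$, the pair $(\omega_T,\Omega_T)$ differs by
$O(e^{-\nu\lambda})$ from the product structures
\begin{align*}
 (\omega_1+dp_2\wedge dq_2,\ \Omega_1\wedge dz_2)&\quad\text{on }\{t\le\lambda/2\},\\
 (dp_1\wedge dq_1+\omega_2,\ dz_1\wedge\Omega_2)&\quad\text{on }\{t\ge-\lambda/2\}.
\end{align*}
In particular, on the neck it differs from the flat structure
\[
 (dt\wedge d\theta+dp_1\wedge dq_1+dp_2\wedge dq_2,\ d\zeta\wedge dz_1\wedge dz_2)
\]
by $O(\epsilon(t))$, where $\epsilon(t):=e^{-\nu(\lambda-|t|)}$.
\end{proposition}

\begin{proof}
On $\{t\le\lambda/2\}$ we have $|w_2|\le e^{-\lambda/2}$, and the terms that are
cut off or involve $u_2$ are $O(e^{-\nu\lambda})$. The other half is symmetric.
So the estimates hold for $\tilde\omega_T$ in place of $\omega_T$. It follows
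that $\tilde\omega_T$ is K\"ahler, with uniformly bounded geometry and Ricci
potential $O(e^{-\nu\lambda})$. Compressing the neck shows that
Lemma~\ref{l:inverse} applies. The nonlinear terms of the Monge--Amp\`ere
equation satisfy uniform quadratic estimates. Hence the contraction principle
gives $\omega_T=\tilde\omega_T+i\partial\bar\partial\varphi$ with
$\|\varphi\|_{C^{2,1/2}}=O(\lambda^Ce^{-\nu\lambda})$. Schauder estimates give
the higher derivatives.
\end{proof}

\subsection{Hyperk\"ahler rotation}\label{ss:rotation}
The metric of Theorem~\ref{t:ALH} is hyperk\"ahler. Let $J$ be the complex
structure on $S^\circ$ with K\"ahler form $\re\Omega$ and holomorphic $2$-form
\[
 \Omega'=\im\Omega+i\omega .
\]
A surface $\Sigma\subset S_1^\circ$ is $J$-holomorphic if and only if
$\Sigma\times C_2$ is special Lagrangian of phase $0$ in $Z_1$. The same holds
for $C_1\times\Sigma$ in $Z_2$.

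In the flat model of the end, $t+ip$ and $q+i\theta$ are holomorphic coordinates
for $J$, and $\Omega'=d(t+ip)\wedge d(q+i\theta)$. Suppose that $\re\tau$ is
rational with denominator $m$. Then the flat end is the quotient, by a free
isometric action of $\ZZ/m$, of the product of a half-cylinder and an elliptic
curve. We apply the compactification theorem of Haskins, Hein and Nordstr\"om
\cite[Theorem 3.1 and its proof]{HHN}. It says that a complex structure which is
exponentially asymptotic to such a model extends over the divisor at infinity of
the model, after a diffeomorphism of the end which is exponentially close to the
identity. Thus $J$ makes $\check S$ a compact complex surface, and
\[
 D\cong\CC/(\ell\im\tau\,\ZZ+2\pi i\,\ZZ)
\]
is a curve along which $\Omega'$ has a simple pole. The surface $\check S$ is
simply connected and $K_{\check S}=-D$, so it is rational, with
$K_{\check S}^2=D^2=0$. If a curve in $\check S$ meets $D$ transversally, then
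its end converges exponentially to a flat cylinder
$\{q=\const,\ \theta=\const\}$.

Restriction of line bundles defines a homomorphism
$\chi:F^\perp\to\Pic^0(D)\cong D$. By the residue theorem and Abel's theorem,
\begin{equation}\label{eq:period}
 \chi(\gamma)=\pm\frac1{i\ell}\int_\gamma\Omega'\qquad
 \text{for }\gamma\in H_2(S^\circ).
\end{equation}
In particular $\chi(F)=\pm2\pi i\re\tau$ has order $m$.

\section{Rational curves on the rotated surface}\label{s:curves}

The dense set in Theorem~\ref{t:main} consists of the following blocks.

\begin{definition}\label{d:general}
A block is \emph{$k_0$-general} if
\begin{enumerate}
\item[(a)] $\re\tau$ is rational with denominator $m>k_0$,
\item[(b)] $\check S$ contains no smooth rational curve of self-intersection
$-2$, and
\item[(c)] for every irreducible rational curve $\Sigma\subset\check S$ with
$\Sigma\cdot F=1$ and arithmetic genus at most $k_0$, the normalization map
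$\PP^1\to\check S$ is an immersion.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:curves}
Assume \textup{(a)} and \textup{(b)}. Let $\beta\in H_2(\check S)$ satisfy
$\beta\cdot F=1$ and $k:=(\beta^2+1)/2\le k_0$.
\begin{enumerate}
\item The surface $\check S$ is the blow-up of $\PP^2$ in nine distinct points of
a smooth cubic, in such a way that $\beta=e_9+kF$.
\item Every effective divisor in the class $\beta$ which does not contain $D$ is
reduced and irreducible.
\item If \textup{(c)} also holds, exactly $n_k$ of these divisors are rational
curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be an irreducible curve disjoint from $D$. By adjunction, the Hodge index
theorem and (b), its class is a multiple of $F$. Since $\chi(G)=0$, it is a
multiple of $mF$. Note also that the class $\beta-jF$ has arithmetic genus $k-j$.

The class $\sigma=\beta-kF$ is effective by Riemann--Roch. A divisor in this
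class has one component of degree one, and the class of that component is
$\sigma-jF$ with $j\ge0$. Its arithmetic genus is $-j$, so $j=0$ and $\sigma$ is
a $(-1)$-curve. By (b), contracting it gives a del Pezzo surface of degree one,
and the image point lies on no $(-1)$-curve. This proves (1).

A divisor as in (2) has one reduced component meeting $D$, of class $\beta-jmF$
with $j\ge0$. As $0\le k-jm$ and $k<m$, we get $j=0$. This proves (2), and shows
that there is no such divisor if $k<0$.

The image of a genus zero stable map cannot contain $D$. By (2) and (c), each
such map in the class $\beta$ is a birational immersion of $\PP^1$. Its normal
bundle is $\mathcal O(-1)$, so it contributes $1$ to the Gromov--Witten
invariant. By (1) and \cite{BryanLeung}, this invariant is $n_k$.
\end{proof}

\begin{lemma}\label{l:immersed}
Fix a smooth plane cubic $D$ and $k\ge0$. On the blow-up of $\PP^2$ in nine
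general points of $D$, every genus zero stable map in the class $e_9+kF$ is an
immersion of $\PP^1$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of nine distinct points on $D$. The moduli space of
stable maps is proper over $\mathcal P$, so the set where the assertion fails is
Zariski closed. Suppose that it is all of $\mathcal P$.

Let $S_0$ be the blow-up of the base points of a general pencil containing $D$.
It is an elliptic surface whose singular fibres are twelve nodal curves. Choose a
one-parameter deformation $S_s$ in $\mathcal P$ and a sequence $s\to0$ along
which $\chi$ is injective. This is possible, since it only excludes countably
many hypersurfaces of $\mathcal P$. No curve in $S_s$ is then disjoint from $D$,
so every genus zero stable map in our class has domain $\PP^1$. By assumption
there are such maps $h_s:\PP^1\to S_s$ which are not immersions. A subsequence
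converges to a stable map $h_0$ to $S_0$.

One component of the domain of $h_0$ maps isomorphically to a section. The other
components form trees, each of which maps into a nodal fibre. Away from these
trees, $h_s$ is an immersion for small $s$. Fix one tree. A small neighbourhood
of the corresponding fibre in the total space of the family has an infinite
cyclic cover, in which the fibre lifts to an infinite chain of $(-2)$-curves. The
tree lifts into a finite subchain $A$.

Let $y$ be a local coordinate on the base of $S_0$ which vanishes at our fibre.
We view $y$ as a function near $A$ on the cover of $S_0$. The chain $A$ contracts
to a rational double point. Therefore a deformation of a neighbourhood of $A$
blows down to a deformation of this singularity \cite{Riemenschneider}. It
follows that $y$ extends holomorphically to a neighbourhood of $A$ in the cover
of the total space.

Let $\Delta_s\subset\PP^1$ be discs which converge to the union of the tree and
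the disc $\{|y|\le r\}$ in the section, for a small $r$. The maps
$h_s|_{\Delta_s}$ lift to the cover, and the lifts lie in the domain of $y$. We
obtain holomorphic functions $y\circ h_s$ on $\Delta_s$ whose boundary values
converge to the circle $|y|=r$, traversed once. By the argument principle,
$y\circ h_s$ takes each value of modulus less than $r/2$ exactly once, counted
with multiplicity. So $h_s$ is an immersion where $|y\circ h_s|<r/2$. On the rest
of $\Delta_s$ it converges smoothly to a part of the section. Hence $h_s$ is an
immersion for small $s$, a contradiction.
\end{proof}

\begin{proposition}\label{p:dense}
The $k_0$-general blocks are dense.
\end{proposition}

\begin{proof}
Start with any block. We keep $\ell$ and $\im\tau$ fixed, and hence also the
elliptic curve $D$. For a blow-up of nine points on $D$, the homomorphism $\chi$
is a point of the nine-dimensional variety $\Hom(F^\perp,D)$. By
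Lemma~\ref{l:immersed}, there is a proper closed subvariety $V$ which contains
$\chi$ whenever the conclusion of that lemma fails for some $k\le k_0$. Only
finitely many of the irreducible hypersurfaces $\{\chi(F)=\const\}$ lie in $V$.
Perturb the block so that $\re\tau$ is rational with a large denominator $m$.
Then (a) holds, and the hypersurface $H=\{\chi(F)=\pm2\pi i\re\tau\}$ does not
lie in $V$. This is true for every identification of $(H_2(\check S),F)$ with the
standard lattice.

Now keep $E$ and $\kappa\cdot E$ fixed. Choose
$\gamma_1,\dots,\gamma_8\in H_2(S^\circ)$ which give a basis of
$H_2(S^\circ)/H_2(Y)$. Together with $F$ they give a basis of $F^\perp$. By the
analogue of \eqref{eq:period} for $(S,E)$, the eight periods
$\int_{\gamma_j}\Omega$ are local coordinates on the space of pencils containing
$E$. The eight numbers $\int_{\gamma_j}\omega=\kappa\cdot\gamma_j$ can be varied
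freely and independently of them. So \eqref{eq:period} shows that, as the block
varies in any small neighbourhood, $\chi$ covers an open subset of $H$.

Consider the conditions $\chi(\gamma)=0$ for $\gamma\in F^\perp$ with
$\gamma^2=-2$, and the conditions $\chi\in V$ for the countably many
identifications of the lattice. Each defines a nowhere dense closed subset of
$H$, so by Baire's theorem we can avoid them all. Then (b) holds, and (c) follows
from Lemma~\ref{l:curves}(1).
\end{proof}

\section{Along the neck}\label{s:neck}

From now on we fix two $k_0$-general blocks and a class $\delta\in W$ of degree
one with $\beta(\delta)=(\beta_1,\beta_2)$ and $k_1,k_2\le k_0$. In this section
and the next we consider sequences of the following data, and omit the index:
\begin{itemize}
\item parameters $T$ with $\lambda\to\infty$ and $\im T$ bounded,
\item almost Calabi--Yau structures $(\omega,\Omega)$ on $X_T$ whose
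$C^4$-distance from $(\omega_T,\Omega_T)$ is at most $e^{-\nu\lambda}$,
\item special Lagrangian immersions $f:L\to X_T$ in the class $\delta$, where $L$
is closed and connected with $b_1(L)=0$.
\end{itemize}
Constants $C$ are independent of the member of the sequence.

Let $\phi$ be the phase of $L$. Put $A=\ell_1\ell_2$ and
$L[a,b]=f^{-1}\{a\le t\le b\}$. On the neck, define closed $1$-forms by
$ds+i\,d\vartheta=e^{-i\phi}d\zeta$. The \emph{excess} is the non-negative
measure
\[
 e=\vol_{\mathrm{flat}}-f^*(ds\wedge dp_1\wedge dp_2)
\]
on $L[-\lambda,\lambda]$. We will use that
$\int_{|t|\le\lambda-R}\epsilon(t)\,dt\le Ce^{-\nu R}$ for all $R\ge0$.

\begin{lemma}\label{l:volume}
We have $\phi=O(1/\lambda)$. The volumes of $f^{-1}\{|t|\ge\lambda\}$ and of the
sets $L[a,a+1]$ are at most $C$, and $e(L[-\lambda,\lambda])\le C$.
\end{lemma}

\begin{proof}
Represent $\delta$ by fixed chains outside the neck and by
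$[-\lambda,\lambda]\times C_1\times C_2$ inside it, up to a bounded twist in
$\theta$. Proposition~\ref{p:metric} gives $\int_\delta\Omega=2\lambda A+O(1)$.
Hence $\phi=O(1/\lambda)$ and $\vol(L)=2\lambda A+O(1)$.

Every regular level set of $t$ on $L[-\lambda,\lambda]$ is homologous in the neck
to $C_1\times C_2$. So for every function $h(t)$,
\[
 \int_{L[a,b]}h(t)\,dt\wedge dp_1\wedge dp_2=A\int_a^bh(t)\,dt .
\]
For $h=(1+C\epsilon)^{-1}$ the integrand has comass at most one. This gives
$\vol L[a,b]\ge A(b-a)-C$ for all intervals in $[-\lambda,\lambda]$. Subtracting
these lower bounds from $\vol(L)$ gives the upper bounds on volume. These in turn
show that the flat volume of $L[-\lambda,\lambda]$ is $2\lambda A+O(1)$. As
$ds-dt=O(1/\lambda)$, the bound on the excess follows.
\end{proof}

We call a level $a$ \emph{$\eta$-flat} if $f$ maps $L[a-1,a+1]$
diffeomorphically onto the graph of three real functions $\theta,q_1,q_2$ of
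\[
 (t,p_1,p_2)\in[a-1,a+1]\times\RR/\ell_1\ZZ\times\RR/\ell_2\ZZ ,
\]
whose first and second derivatives are smaller than $\eta$. We always take
$\eta\le1$.

\begin{lemma}\label{l:flat}
For each $\eta>0$ there are $\eta'>0$ and $R$ such that, for large $\lambda$,
every level $a$ with $|a|\le\lambda-R$ and $e(L[a-2,a+2])<\eta'$ is $\eta$-flat.
\end{lemma}

\begin{proof}
Otherwise we can translate in $t$ and pass to a limit. The limit is a special
Lagrangian current without boundary in the flat neck, with zero excess. Its
oriented tangent planes all equal
$\partial_t\wedge\partial_{p_1}\wedge\partial_{p_2}$, so it is a sum of parallel
flat cylinders with positive multiplicities. Its level sets are homologous to
$C_1\times C_2$, so there is one cylinder, with multiplicity one. Allard's
theorem now gives a contradiction.
\end{proof}

The next lemma is the first use of $b_1(L)=0$.

\begin{lemma}\label{l:exact}
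Let $a<b$ be $\eta$-flat levels. Then $f^*dq_1$ and $f^*dq_2$ are exact on
$L[a,b]$. Moreover, $f^*dq_2$ is exact on $f^{-1}\{t\le a\}$ and $f^*dq_1$ is
exact on $f^{-1}\{t\ge b\}$.
\end{lemma}

\begin{proof}
The two level sets are tori, which cut $L$ into three pieces. Since
$H_1(L,\RR)=0$, the Mayer--Vietoris sequence shows that the first real homology
of each piece is generated by that of its boundary. The forms are closed on the
pieces in question and exact on their boundaries.
\end{proof}

\begin{proposition}\label{p:neck}
For each $\eta>0$ there is an $R$ such that the following holds for large
$\lambda$. Every level $a$ with $|a|\le\lambda-R$ is $\eta$-flat, and the
functions $q_1$, $q_2$ and $\vartheta=\theta\cos\phi-t\sin\phi$ have oscillation
less than $\eta$ on $L[-\lambda+R,\lambda-R]$.
\end{proposition}

\begin{proof}
A direct expansion gives
\begin{align}
 \re(e^{-i\phi}d\zeta\wedge dz_1\wedge dz_2)
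 &=ds\wedge dp_1\wedge dp_2+dq_1\wedge\xi_1+dq_2\wedge\xi_2,\label{eq:re}\\
 \im(e^{-i\phi}d\zeta\wedge dz_1\wedge dz_2)
 &=d\vartheta\wedge dp_1\wedge dp_2+dq_1\wedge\xi_1'+dq_2\wedge\xi_2',\label{eq:im}
\end{align}
where
\begin{align*}
 \xi_1&=ds\wedge dq_2+d\vartheta\wedge dp_2, & \xi_2&=-d\vartheta\wedge dp_1,\\
 \xi_1'&=d\vartheta\wedge dq_2-ds\wedge dp_2, & \xi_2'&=ds\wedge dp_1 .
\end{align*}
Each of these four closed $2$-forms $\xi$ has integral zero over
$C_1\times C_2$. Let $a<b$ be $\eta_0$-flat levels. By Lemma~\ref{l:exact} and
Stokes' theorem,
\begin{equation}\label{eq:stokes}
 \int_{L[a,b]}dq_i\wedge\xi=\int_{\partial L[a,b]}q_i\,\xi=O(\eta_0).
\end{equation}
For the last step, we subtract a constant from $q_i$ on each of the two boundary
tori separately.

On $L$, the left side of \eqref{eq:re} is $(1+O(\epsilon))\vol_{\mathrm{flat}}$.
So \eqref{eq:stokes} and Lemma~\ref{l:volume} give
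\begin{equation}\label{eq:excess}
 e(L[a,b])\le C\eta_0+C\int_a^b\epsilon(t)\,dt .
\end{equation}
Given $\eta$, take $\eta'$ from Lemma~\ref{l:flat}. Choose $\eta_0$ small and
$R_0$ large, so that the right side of \eqref{eq:excess} is less than $\eta'$
whenever $|a|,|b|\le\lambda-R_0$. The total excess is bounded. So, by
Lemma~\ref{l:flat}, there are $\eta_0$-flat levels $a$ and $b$ whose distances
from $-\lambda$ and $\lambda$ respectively lie between $R_0$ and a constant $R_1$
independent of $\lambda$. By \eqref{eq:excess} and Lemma~\ref{l:flat}, all levels
in $[a+2,b-2]$ are $\eta$-flat. This proves the first assertion.

Now let $a<b$ be any two levels in $[-\lambda+R,\lambda-R]$. A bar denotes the
average over a level set with respect to $dp_1\wedge dp_2$. Integrate
\eqref{eq:im} over $L[a,b]$. Its left side is $O(\epsilon)$ on $L$, so
\eqref{eq:stokes} gives
\[
 \bar\vartheta(b)-\bar\vartheta(a)=O(\eta)+O(e^{-\nu R}).
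\]
Next, $\omega\wedge dp_2$ vanishes on $L$, and it equals
$dt\wedge d\theta\wedge dp_2-dq_1\wedge dp_1\wedge dp_2$ up to $O(\epsilon)$. The
first term integrates to zero over $L[a,b]$, because $d\theta\wedge dp_2$
integrates to zero over each level set. Hence
$\bar q_1(b)-\bar q_1(a)=O(e^{-\nu R})$, and similarly for $q_2$. On a single
level set the three functions have oscillation $O(\eta)$. Decreasing $\eta$ and
increasing $R$ proves the second assertion.
\end{proof}

\section{Near the two ends}\label{s:ends}

We keep the sequence of Section~\ref{s:neck}. For an irreducible rational curve
$\Sigma\subset\check S_i$ of degree one, let $\Sigma^\circ\cong\CC$ be the
normalization of $\Sigma\setminus D_i$.

\begin{proposition}\label{p:ends}
After passing to a subsequence, there are rational curves
$\Sigma_i\subset\check S_i$ in the classes $\beta_i$ and horizontal circles
$C_i\subset E_i$ with the following property. Up to reparametrization, $f$
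converges in $C^2$ over compact subsets of $Z_1$ to the immersion
$\Sigma_1^\circ\times C_2\to Z_1$, and over compact subsets of $Z_2$ to the
immersion $C_1\times\Sigma_2^\circ\to Z_2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:volume}, we may assume that the currents $f_*[L]$ converge on
$Z_i$ to special Lagrangian currents $N_i$ of phase $0$. We discuss $N_1$, the
other case being symmetric.

\emph{Step one: the limit is a product.}
For a special Lagrangian $3$-plane $\Pi$ of phase $\phi$ and any vector $v$, we
have $\iota_v\im(e^{-i\phi}\Omega)|_\Pi=-*(\iota_v\omega|_\Pi)$. Apply this to
$v=\partial_{p_2}$ and the product structure on $Z_1$. We get
\[
 -\,dq_2\wedge\im(e^{-i\phi}\Omega_1)\big|_\Pi=\big|dq_2|_\Pi\big|^2\vol_\Pi .
\]
Given $\eta$, take $R$ as in Proposition~\ref{p:neck} and put
$L_-=f^{-1}\{t\le-\lambda+R\}$. On $L_-$ the identity holds up to an error which
tends to zero, and the volume of $L_-$ is bounded. By Lemma~\ref{l:exact}, $q_2$
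is single valued on $L_-$. We normalize it to be $O(\eta)$ on $\partial L_-$.
Then Stokes' theorem gives
\[
 \int_{L_-}|dq_2|^2=-\int_{\partial L_-}q_2\,\im(e^{-i\phi}\Omega_1)+o(1)
 =O(\eta)+o(1).
\]
We can take $\eta$ arbitrarily small and $R$ arbitrarily large. So $dq_2$
vanishes on almost every tangent plane of $N_1$.

These planes are Lagrangian, so they contain $\partial_{p_2}$. As $N_1$ has no
boundary, it is invariant under the circle action generated by $\partial_{p_2}$.
Its quotient is an integral $2$-cycle in $S_1^\circ\times S^1$ whose tangent
planes are $J$-complex lines tangent to the first factor. View $S^1$ as the unit
circle in $\CC^*$. By King's theorem \cite{King}, this cycle is a holomorphic
chain, and the second coordinate is constant on each of its components. Therefore
\[
 N_1=\sum_j m_j\,\Sigma^j\times C^j,
\]
with irreducible $J$-holomorphic curves $\Sigma^j\subset S_1^\circ$, integers
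$m_j>0$ and horizontal circles $C^j$.

\emph{Step two: the class of the limit.}
By Proposition~\ref{p:neck}, outside a compact set $N_1$ is a single graph of
multiplicity one, on which $\theta_1$ and $q_1$ converge as $t_1\to\infty$. So
the sum is finite, and the closure of $\sum m_j\Sigma^j$ in $\check S_1$ adds one
point of $D_1$. By the Remmert--Stein theorem, this closure is an effective
divisor $\Sigma_1$ which does not contain $D_1$. In the same way we get
$\Sigma_2$.

Currents of bounded mass which converge weakly on a compact set are eventually
homologous, and $L$ is a graph over the rest of the neck. So $\delta$ is the
class of a cycle \eqref{eq:cycle} with $[G_i]=[\Sigma_i]$.
Lemma~\ref{l:dictionary} gives $[\Sigma_i]=\beta_i$. By Lemma~\ref{l:curves}(2),
$\Sigma_1$ is reduced and irreducible. Thus
$N_1=(\Sigma_1\setminus D_1)\times C_2$ with multiplicity one.

\emph{Step three: the curve is rational.}
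Remove from $\Sigma_1$ small balls around its singular points and around its
point on $D_1$, and call the result $P$. This is a connected surface. By Allard's
theorem, $L$ eventually contains a copy of $P\times C_2$. If $P$ had positive
genus, it would contain two loops which meet transversally in one point. Then $L$
would contain a torus and a loop with intersection number one, contradicting
$b_1(L)=0$. So $\Sigma_1$ is rational. By Definition~\ref{d:general}(c), all its
local branches are smooth.

\emph{Step four: multiple points are not smoothed.}
Let $B$ be one of the balls around a singular point. Then $\Sigma_1\cap B$ is a
union of embedded discs $\Delta_1,\dots,\Delta_r$ which meet only at the centre.
The compact $3$-manifold $f^{-1}(B\times E_2)$ has $r$ boundary tori. Suppose
that two of them lie in the same component. Join them by an arc in this component
and by an arc in $P\times C_2$. The resulting loop meets one of the tori once,
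which again contradicts $b_1(L)=0$. As $L$ is connected, there are therefore
exactly $r$ components $L_1,\dots,L_r$, each with one boundary torus.

The current $f_*[L_j]$ is special Lagrangian and has no boundary in the interior
of $B\times E_2$. Any subsequential limit is supported in
$\bigcup_l\Delta_l\times C_2$. By the constancy theorem it has constant
multiplicity on each $\Delta_l\times C_2$, and these multiplicities can be read
off near $\partial B$. So the limit is $\Delta_j\times C_2$ with multiplicity
one. By Allard's theorem, $f|_{L_j}$ converges to this sheet in $C^2$.
\end{proof}

By Lemma~\ref{l:curves}(3), there are exactly $n_{k_1}n_{k_2}$ possible pairs
$(\Sigma_1,\Sigma_2)$. Since the sequence was arbitrary, we obtain the following
statement about individual spheres.

\begin{corollary}\label{c:type}
For large $\lambda$, every immersed special Lagrangian rational homology sphere
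$L$ in the class $\delta$ has the following properties.
\begin{enumerate}
\item It is diffeomorphic to $S^3$ and has no automorphisms. It is embedded if
$k_1=k_2=0$.
\item Its second fundamental form is bounded by a constant $C$.
\item Near the two ends it is close to the products in
Proposition~\ref{p:ends} for a unique pair $(\Sigma_1,\Sigma_2)$, which we call
its \emph{type}. The type is constant in continuous families.
\end{enumerate}
\end{corollary}

\begin{proof}
By Propositions~\ref{p:neck} and \ref{p:ends}, $L$ is the union of two solid tori
and $[a,b]\times C_1\times C_2$. The meridians of the solid tori are $C_1$ and
$C_2$, so $L\cong S^3$. An automorphism of $f$ is an isometry of $L$ which fixes
the part in the middle of the neck, so it is trivial. If $k_1=k_2=0$, the curves
are smooth and the limits are embeddings. Parts (2) and (3) are immediate from
the two propositions.
\end{proof}

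\section{Concluding the proof of Theorem \ref{t:main}}\label{s:conclude}

It remains to show that each type occurs exactly once. We first do this for one
well-chosen value of $\im T$, and then use a continuity argument.

Fix a pair $(\Sigma_1,\Sigma_2)$. The end of $\Sigma_i$ converges exponentially
to a cylinder $\{q_i=q_i^0,\ \theta_i=\theta_i^0\}$. Let $C_i$ be the horizontal
circle $\{q_i=q_i^0\}$. In $X_T$, the ends of $\Sigma_1^\circ\times C_2$ and
$C_1\times\Sigma_2^\circ$ lie at $\theta=\theta_1^0-\im T$ and
$\theta=\im T-\theta_2^0$. Choose real lifts of the angles $\theta_i^0$, and join
the two ends by a piece which turns through the angle
$2\im T-\theta_1^0-\theta_2^0$. The resulting cycle depends continuously on $T$,
and its class lies over $(\beta_1,\beta_2)$. Changing a lift by $2\pi$ changes
the class by $\pm\alpha$. By Lemma~\ref{l:dictionary}, we can choose the lifts so
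that the class is $\delta$. We then say that $T$ is \emph{matched} to the pair if
$2\im T=\theta_1^0+\theta_2^0$.

\begin{proposition}\label{p:matched}
If $T$ is matched to $(\Sigma_1,\Sigma_2)$ and $\lambda$ is large, then
$(X_T,\omega_T,\Omega_T)$ contains exactly one special Lagrangian sphere of this
type in the class $\delta$.
\end{proposition}

\begin{proof}
\emph{Existence.}
The two solid tori are asymptotic to the same flat cylinder. Interpolating
between them over $|t|\le1$ gives an immersion $f^0:S^3\to X_T$ in the class
$\delta$. By Proposition~\ref{p:metric}, the pull-backs of $\omega_T$ and
$\im\Omega_T$ are $O(e^{-\nu\lambda})$ with all derivatives. In particular
$\phi=\arg\int_\delta\Omega_T=O(e^{-\nu\lambda})$.

Use $\omega_T$ to identify normal vector fields along $f^0$ with $1$-forms $v$ on
$S^3$, and let $f_v$ be the corresponding exponential deformation. The map
\[
 v\longmapsto\big(f_v^*\omega_T,\ f_v^*\im(e^{-i\phi}\Omega_T)\big)
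\]
takes values in pairs of exact forms, because $H^2(S^3)=0$ and by the choice of
$\phi$. Its value at $0$ is $O(e^{-\nu\lambda})$. Its derivative at $0$ is
$v\mapsto(dv,-d{*v})$ up to an error $O(e^{-\nu\lambda})$, and its nonlinear
terms satisfy uniform quadratic estimates from $C^{1,1/2}$ to $C^{0,1/2}$.
Lemma~\ref{l:inverse} applies to the induced metric on $S^3$. Together with the
Hodge decomposition, it shows that $v\mapsto(dv,-d{*v})$ has an inverse of norm
at most $C\lambda^C$. The contraction principle gives a zero with
$\|v\|_{C^{1,1/2}}=O(\lambda^Ce^{-\nu\lambda})$. By elliptic regularity,
$f^1:=f_v$ is a special Lagrangian immersion with uniformly bounded geometry, and
it has the required type.

\emph{Uniqueness.}
Consider a sequence of matched parameters with $\lambda\to\infty$, and special
Lagrangian spheres $f$ of this type in the class $\delta$. Since
$\lambda\phi\to0$, Proposition~\ref{p:neck} shows that $\theta$, $q_1$ and $q_2$
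are almost constant on the part of $L$ in the neck. Comparing with
Proposition~\ref{p:ends} at both ends, we see that these constants are those of
the common asymptotic cylinder. In particular, the circles in
Proposition~\ref{p:ends} are the circles $\{q_i=q_i^0\}$. Hence, after
reparametrization, the $C^1$-distance between $f$ and $f^1$ tends to zero.

The immersion $f^1$ has an immersed Weinstein neighbourhood of uniform size. In
it, $f$ is the graph of a $C^1$-small closed $1$-form on $S^3$, which we write as
$dh$. The special Lagrangian condition has the form $Q(x,dh,\nabla^2h)=0$, where
$Q(x,0,0)=0$ and $Q$ is elliptic for small $dh$ and $\nabla^2h$. Integrating the
derivative of $Q$ along the segment from $0$ to $h$ gives a linear elliptic
equation for $h$ with no term of order zero. By the strong maximum principle, $h$
is constant. So $f=f^1$ for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
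The $k_0$-general blocks are dense by Proposition~\ref{p:dense}. Enlarge the
given interval for $\im T$ to a compact interval $B$ which contains a matched
value for each of the finitely many pairs. Fix $\lambda$ so large that
Corollary~\ref{c:type} holds for $\im T\in B$ and Proposition~\ref{p:matched}
holds for all pairs.

Let $\mathcal M$ be the space of pairs $(\im T,f)$, where $\im T\in B$ and $f$ is
an immersed special Lagrangian rational homology sphere in $(X_T,\omega_T)$ in
the class $\delta$. The projection $\mathcal M\to B$ is a local homeomorphism by
the deformation theory recalled in Section~\ref{ss:SL}. The spheres have bounded
volume and, by Corollary~\ref{c:type}, bounded second fundamental form. So every
sequence of them has a subsequence which converges, after reparametrization, to a
special Lagrangian immersion of $S^3$. Hence $\mathcal M$ is compact, and
$\mathcal M\to B$ is a finite covering.

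The type is locally constant on $\mathcal M$. By Proposition~\ref{p:matched}, the
part of $\mathcal M$ of a given type has degree one over $B$. So every fibre of
$\mathcal M\to B$ has exactly $n_{k_1}n_{k_2}$ elements. By
Corollary~\ref{c:type}, each of them is an $S^3$ without automorphisms and
contributes $1$ to $I(\delta)$. Formula \eqref{eq:GW} now gives
$I(\delta)=\GW_{\beta(\delta)}(\check X)$.

Finally, fix $T$. Corollary~\ref{c:type} holds for all almost Calabi--Yau
structures in a neighbourhood of $(\omega_T,\Omega_T)$. If a sequence of such
structures converges to $(\omega_T,\Omega_T)$, then their spheres subconverge to
the spheres just counted. Each of the latter persists and is locally unique. So
the count is the same on a smaller neighbourhood.
\end{proof}

\begin{remark}\label{r:degreeZero}
If $\delta\in W$ has degree zero, then $I(\delta)=0$ for large $\lambda$. Indeed,
$\int_\delta\Omega_T$ is bounded. By the monotonicity formula, the image of a
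connected special Lagrangian $L$ in this class has bounded diameter. So it lies
in one of the two regions of Proposition~\ref{p:metric}, say the first. If
$b_1(L)=0$, then $dz_2$ is exact on $L$ and $\int_L\Omega_1\wedge dz_2=0$. This
gives $\vol(L)=O(e^{-\nu\lambda})\vol(L)$, which is impossible.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{Bera} G.~Bera, \emph{Associative submanifolds in twisted connected sum
$G_2$-manifolds}, preprint, 2022.

\bibitem{Braun} A.~Braun, M.~Del Zotto, J.~Halverson, M.~Larfors, D.~Morrison and
S.~Sch\"afer-Nameki, \emph{Infinitely many M2-instanton corrections to M-theory
on $G_2$-manifolds}, J. High Energy Phys. (2018).

\bibitem{BryanLeung} J.~Bryan and N.~C. Leung, \emph{The enumerative geometry of
K3 surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{Chen} X.~Chen, \emph{A simple proof that rational curves on K3 are
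nodal}, Math. Ann. \textbf{324} (2002).

\bibitem{ChiuLiLin} S.-K. Chiu, Y.~Li and Y.-S. Lin, \emph{From tropical curves
to special Lagrangians}, arXiv:2509.04843.

\bibitem{ChiuLin} S.-K. Chiu and Y.-S. Lin, \emph{Special Lagrangian submanifolds
in K3-fibered Calabi--Yau 3-folds}, arXiv:2410.17662.

\bibitem{Gross} M.~Gross, \emph{Toric degenerations and Batyrev--Borisov
duality}, Math. Ann. \textbf{333} (2005).

\bibitem{HarveyLawson} R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries},
Acta Math. \textbf{148} (1982).

\bibitem{HHN} M.~Haskins, H.-J. Hein and J.~Nordstr\"om, \emph{Asymptotically
cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015).

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic
surfaces}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{HeinSun} H.-J. Hein and S.~Sun, \emph{Calabi--Yau manifolds with
isolated conical singularities}, Publ. Math. IH\'ES \textbf{126} (2017).

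\bibitem{HSS} S.~Hosono, M.-H. Saito and J.~Stienstra, \emph{On the mirror
symmetry conjecture for Schoen's Calabi--Yau 3-folds}, in: Integrable systems and
algebraic geometry (Kobe/Kyoto, 1997), World Scientific, 1998.

\bibitem{Joyce02} D.~Joyce, \emph{On counting special Lagrangian homology
3-spheres}, Contemp. Math. \textbf{314} (2002), arXiv:hep-th/9907013.

\bibitem{Joyce08} D.~Joyce, \emph{Configurations in abelian categories IV.
Invariants and changing stability conditions}, Adv. Math. \textbf{217} (2008),
arXiv:math/0410268.

\bibitem{King} J.~King, \emph{The currents defined by analytic varieties}, Acta
Math. \textbf{127} (1971).

\bibitem{Kovalev} A.~Kovalev, \emph{Twisted connected sums and special Riemannian
holonomy}, J. Reine Angew. Math. \textbf{565} (2003).

\bibitem{Leung} N.~C. Leung, \emph{Topological quantum field theory for
Calabi--Yau threefolds and $G_2$ manifolds}, arXiv:math/0208124.

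\bibitem{Li} J.~Li, \emph{A degeneration formula of GW-invariants}, J.
Differential Geom. \textbf{60} (2002).

\bibitem{MakRuddat} C.~Y. Mak and H.~Ruddat, \emph{Tropically constructed
Lagrangians in mirror quintic threefolds}, Forum Math. Sigma \textbf{8} (2020),
arXiv:1904.11780.

\bibitem{McLean} R.~McLean, \emph{Deformations of calibrated submanifolds}, Comm.
Anal. Geom. \textbf{6} (1998).

\bibitem{Riemenschneider} O.~Riemenschneider, \emph{Familien komplexer R\"aume
mit streng pseudokonvexer spezieller Faser}, Comment. Math. Helv. \textbf{51}
(1976).

\bibitem{Schoen} C.~Schoen, \emph{On fiber products of rational elliptic surfaces
with section}, Math. Z. \textbf{197} (1988).

\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Australian
National University, 1983.

\bibitem{STY} I.~Smith, R.~Thomas and S.-T. Yau, \emph{Symplectic conifold
transitions}, J. Differential Geom. \textbf{62} (2002).

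\bibitem{Talbot} T.~Talbot, \emph{Gluing and deformations of asymptotically
cylindrical special Lagrangians}, preprint, 2017.

\bibitem{TianYau} G.~Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with
zero Ricci curvature I}, J. Amer. Math. Soc. \textbf{3} (1990).

\end{thebibliography}
}
\end{document}
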